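\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ep}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\av}[2]{\|#1\|_{\underline L^2(#2)}}

\begin{document}

\title{\bf The Optimal Convergence Rate\\ in Nonlinear Elliptic Homogenization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For Euler--Lagrange systems of uniformly convex periodic energies, we show that $1/2$ is the optimal exponent of convergence in $L^2$ on Lipschitz and $C^1$ domains. This holds for both Dirichlet and Neumann conditions, even if the homogenized solution is a linear function. The corresponding exponent for linear systems is $1$. The proof rests on the construction, for each $\alpha<1/2$, of an autonomous uniformly convex system with a nonzero $C^\alpha$ solution that vanishes on the boundary of a half-plane. The range of $\alpha$ is sharp. As further consequences, the weak maximum principle and uniqueness in the classical Dirichlet problem both fail for a smooth uniformly convex integrand in two dimensions.

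\medskip
\noindent{\it MSC2020:} 35B27, 35J57, 49N60.

\noindent{\it Keywords:} homogenization; nonlinear systems; convergence rates; boundary layers; maximum principle.
\end{abstract}

\section{Introduction}

This paper determines the best exponent in the $L^2$ error estimate for periodic homogenization of uniformly convex variational systems in Lipschitz domains. The energy method gives the exponent $1/2$. For linear systems, boundary estimates and duality raise it to $1$. We show that in the nonlinear case the exponent $1/2$ cannot be improved. The reason is a boundary phenomenon for systems with no oscillating coefficients at all: a small oscillation of the boundary values can be amplified, one scale after another, as it travels into the domain.

To state the results, let
\begin{equation}\label{op}
\mathcal L_\ep(u)=-\dv A(x/\ep,\nabla u),\qquad A(y,\xi)=D_\xi W(y,\xi),
\end{equation}
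where $u$ takes values in $\R^m$. The function $W:\R^d\times\R^{m\times d}\to\R$ is measurable in $y$, is $C^{1,1}$ in $\xi$, and satisfies
\begin{equation}\label{convex}
\kappa_1 I\le D^2_\xi W\le\kappa_2 I
\end{equation}
for some $\kappa_1,\kappa_2>0$. We also require that
\begin{equation}\label{per}
W(y+z,\xi)=W(y,\xi)\quad\text{for }z\in\mathbb Z^d,\qquad W(y,0)=0,\qquad A(y,0)=0.
\end{equation}
The homogenized operator is denoted by $\mathcal L_0(u)=-\dv\widehat A(\nabla u)$. Given a bounded Lipschitz domain $\Omega$ and $u_0\in H^2(\Omega;\R^m)$, we compare $u_0$ with the weak solution of the Dirichlet problem
\begin{equation}\label{DP}
\mathcal L_\ep(u_\ep)=\mathcal L_0(u_0)\ \text{ in }\Omega,\qquad u_\ep=u_0\ \text{ on }\partial\Omega,
\end{equation}
and with that of the Neumann problem
\begin{equation}\label{NP}
\int_\Omega\big\{A(x/\ep,\nabla u_\ep)-\widehat A(\nabla u_0)\big\}\cdot\nabla\varphi=0
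\ \text{ for all }\varphi\in H^1(\Omega;\R^m),\quad \int_\Omega(u_\ep-u_0)=0.
\end{equation}
In both cases one has
\begin{equation}\label{half}
\|u_\ep-u_0\|_{L^2(\Omega)}\le C\ep^{1/2}\|u_0\|_{H^2(\Omega)}
\end{equation}
(see Section 2). Our main result is the following lower bound.

\begin{theorem}\label{main-1}
Let $d\ge2$, $s\ge1$ and $\gamma>1-\frac1{2s}$. There exist an integer $m$, an integrand $W$ satisfying \eqref{convex}--\eqref{per}, a bounded $C^s$ domain $\Omega\subset\R^d$, a linear function $u_0(x)=Mx$, and a sequence $\ep_j\to0$, such that the solutions of both \eqref{DP} and \eqref{NP} satisfy
\begin{equation}\label{lower}
\|u_{\ep_j}-u_0\|_{L^2(\Omega)}\ge\ep_j^{\gamma}.
\end{equation}
Moreover, $A(y,\xi)$ is Lipschitz in $y$ and depends on only one coordinate of $y$. In particular, the exponent $1/2$ in \eqref{half} is optimal in the class of $C^1$ domains.
\end{theorem}

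For linear elasticity, and for symmetric linear systems, Shen \cite{Shen} proved that
\begin{equation}\label{linear}
\|u_\ep-u_0\|_{L^{2d/(d-1)}(\Omega)}\le C\ep\|u_0\|_{H^2(\Omega)}
\end{equation}
in every bounded Lipschitz domain, for bounded measurable coefficients (see also \cite{AL,KLS,Suslina}). His proof pairs the boundary layer with the solution of a dual problem, which is controlled by a Rellich estimate down to the scale $\ep$. For a nonlinear operator the dual problem has coefficients that depend on $u_\ep$. They need not be periodic or continuous, and the argument does not apply.

Estimates of order $\ep^{1/2}$ for monotone operators in bounded domains may be found in \cite{Pastukhova,WXZ1}; see \cite{FN} for random operators. Wang, Xu and Zhao \cite{WXZ2} mention the maximum principle as a route to the sharp rate for scalar equations, and ask for a method that avoids it. By Theorem \ref{main-1}, no method that also covers systems can give the rate $O(\ep)$, however many derivatives $\partial\Omega$ is assumed to have. A different nonlinear boundary effect, the discontinuity of the effective boundary data, was found by Feldman and Zhang \cite{FZ}.

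The main ingredient in the proof of Theorem \ref{main-1} concerns the autonomous system
\begin{equation}\label{auto}
\dv DF(\nabla v)=0
\end{equation}
in the half-plane $\R^2_+=\{(x,t):t>0\}$.

\begin{theorem}\label{main-2}
Let $n\ge3$ be an integer, $0<\alpha<\frac12-\frac1n$ and $m=8(n+2)$. There exist a $C^{1,1}$ function $F$ on $\R^{m\times2}$ satisfying \eqref{convex}, and a solution $v\in C^{1,1}_{\rm loc}(\R^2_+;\R^m)$ of \eqref{auto}, such that
\begin{equation}\label{size}
c\,t^\alpha\le|v(x,t)|\le Ct^\alpha,\qquad c\,t^{\alpha-1}\le|\nabla v(x,t)|\le Ct^{\alpha-1}.
\end{equation}
On the other hand, if $F$ satisfies \eqref{convex} and $\frac12\le\alpha<1$, then every solution $v\in H^1_{\rm loc}(\R^2_+)$ of \eqref{auto} with $|v|\le Ct^\alpha$ is identically zero.
\end{theorem}

The solution in \eqref{size} is $C^\alpha$ up to the boundary and vanishes there, yet it has infinite energy near every boundary point. This has consequences for the classical class of smooth integrands in the plane, where all solutions are smooth in the interior by Morrey's theorem.

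\begin{theorem}\label{main-3}
There is a function $F\in C^\infty(\R^{40\times2})$ satisfying \eqref{convex} with the following properties.
\begin{enumerate}
\item[(i)] For every bounded $C^1$ domain $\Omega\subset\R^2$ and every $K>0$, there is a minimizer $u$ of $\int_\Omega F(\nabla u)$ with Lipschitz boundary values such that
\[
\|u\|_{L^\infty(\Omega)}> K\|u\|_{L^\infty(\partial\Omega)}.
\]
\item[(ii)] In a square $Q$, the system \eqref{auto} has two different solutions in $C^\infty(Q)\cap C(\overline Q)$ that agree on $\partial Q$.
\end{enumerate}
\end{theorem}

Part (i) is in contrast with the Agmon--Miranda maximum principle for linear systems, which in smooth domains holds uniformly in $\ep$ for H\"older continuous periodic coefficients \cite{AL}.

We now describe the approach. The solution $v$ is a lacunary sum of waves. The wave of length $b^k$ has amplitude $b^{k\alpha}$, and it is switched on at the height where the preceding wave dies out. That a nonlinear equation can convert rapid oscillation into a slow mode is the idea behind Wolff's gap series for the $p$-Laplacian \cite{Wolff}. There the maximum principle prevents any growth of the amplitude. Since \eqref{auto} is autonomous, the gradient of each wave must carry the phases of all longer waves, and it must do so with finitely many components. We achieve this by letting the profile of the waves run along an embedded solenoid, in the manner of the Smale--Williams attractor \cite{Smale}. The integrand is then obtained from a null Lagrangian, a device that \v Sver\'ak and Yan \cite{SY} used for interior singularities. Finally, a laminate whose layers are cut by a slightly corrugated boundary supplies the shortest wave, with amplitude $\ep$.

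The limitations of the construction are these. The number of components and the ratio $\kappa_2/\kappa_1$ grow as $\gamma\to1/2$. For the Dirichlet problem, growth of the constants is unavoidable by Theorem \ref{upper}. The integrand in Theorem \ref{main-1} is not $C^2$. We do not determine the best exponent in $C^s$ domains for fixed $s>1$. We obtain examples for elasticity only in high dimensions (Remark \ref{elastic}).

Section 2 contains the proof of \eqref{half}. The wave profile is constructed in Section 3, and Theorem \ref{main-2} is proved in Section 4. In Section 5 we establish a lower bound for solutions near the boundary and deduce Theorem \ref{main-3}. The proof of Theorem \ref{main-1} is given in Section 6.

We identify $\C^k$ with $\R^{2k}$, with the inner product $\langle a,b\rangle=\operatorname{Re}\sum_j a_j\overline{b_j}$. The columns of a matrix $\xi$ are $\xi_1,\xi_2,\dots$, and $\nabla^\perp w=(-\partial_2w,\partial_1w,0,\dots,0)$. We write $\av{g}{E}=|E|^{-1/2}\|g\|_{L^2(E)}$. Constants $C$ and $c$ are independent of $\ep$.

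\section{Convergence rates in $L^2$}

This section records the upper bound for systems. The argument is the usual two-scale expansion (compare \cite{Pastukhova,WXZ1}).

\begin{theorem}\label{upper}
Suppose that $W$ satisfies \eqref{convex}--\eqref{per}, $\Omega$ is a bounded Lipschitz domain, and $0<\ep<1$. Then \eqref{half} holds for \eqref{DP} and \eqref{NP}. For \eqref{DP} the exponent $\frac12$ may be replaced by $\frac12+\sigma$, where $\sigma>0$ depends only on $\kappa_2/\kappa_1$ and $\Omega$.
\end{theorem}

\begin{proof}
Let $Y=[0,1)^d$. Let $\chi_\xi$ be the periodic solution of $\dv A(y,\xi+\nabla\chi_\xi)=0$ with mean zero, so that $\widehat A(\xi)=\int_YA(y,\xi+\nabla\chi_\xi)$. Let $\phi_\xi$ be the usual periodic skew-symmetric potential with
\[
\dv\phi_\xi=A(y,\xi+\nabla\chi_\xi)-\widehat A(\xi).
\]
By the energy estimate, $\xi\mapsto(\chi_\xi,\phi_\xi)$ is Lipschitz with values in $H^1(Y)$, and it vanishes at $\xi=0$.

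Take a smooth partition of unity $\{\varphi_k\}$ subordinate to a grid of overlapping cubes $Q_k$ of side $2\ep$, with $|\nabla\varphi_k|\le C/\ep$. Summing over $Q_k\Subset\Omega$, and denoting by $\xi^k$ the mean of $\nabla u_0$ on $Q_k$, set
\[
\tilde u=u_0+\ep\sum\varphi_k\chi_{\xi^k}(x/\ep),\qquad
\Sigma=\widehat A(\nabla u_0)+\ep\dv\sum\varphi_k\phi_{\xi^k}(x/\ep).
\]
The second term of $\Sigma$ is divergence free and has compact support in $\Omega$.

Let $f=A(x/\ep,\nabla\tilde u)-\Sigma$ and $\delta(x)=\operatorname{dist}(x,\partial\Omega)$. On a cube $Q_k$ with $3Q_k\Subset\Omega$, the field $f$ would vanish if $\nabla u_0$ and the neighboring $\xi^l$ were all equal to $\xi^k$. By Poincar\'e's inequality, $\|f\|_{L^2(Q_k)}\le C\ep\|\nabla^2u_0\|_{L^2(3Q_k)}$. The rest of $\Omega$ lies in $\{\delta<C\ep\}$, where the $L^2$ norm of $f$ is at most
\[
C\|\nabla u_0\|_{L^2(\{\delta<C'\ep\})}\le C\ep^{1/2}\|u_0\|_{H^2(\Omega)}.
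\]
Testing with $w=u_\ep-\tilde u$ gives $\|\nabla w\|_{L^2}\le C\|f\|_{L^2}$. Since $\|\tilde u-u_0\|_{L^2}\le C\ep\|\nabla u_0\|_{L^2}$, we obtain \eqref{half}.

In the Dirichlet case, Hardy's inequality applied to $\delta^\sigma w$ gives $\|\delta^{\sigma-1}w\|_{L^2}\le C\|\delta^\sigma\nabla w\|_{L^2}$ for small $\sigma\ge0$. Testing with $\delta^{2\sigma}w$, and taking $\sigma$ small, yields
\[
\|w\|_{L^2}\le C\|\delta^\sigma\nabla w\|_{L^2}\le C\|\delta^\sigma f\|_{L^2}\le C\ep^{\frac12+\sigma}\|u_0\|_{H^2(\Omega)}.\qedhere
\]
\end{proof}

\section{An almost-periodic profile}

In this section we construct a curve $\Phi$ that behaves like $e^{ix}$ under differentiation, but for which $\Phi(x/b)$ is a Lipschitz function of $\Phi(x)$. It is essential that the Lipschitz constant be a small power of $b$. For two given points $x,\tilde x$ we write $[g]=g(x)-g(\tilde x)$.

\begin{lemma}\label{profile}
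Let $n\ge3$ and $B\ge2$ be integers, and let $b=B^n$. There is a function $\Phi:\R\to\C^{n+2}$, with $|\Phi|=1$ and with bounded derivatives of all orders, such that for all $x,\tilde x\in\R$,
\begin{equation}\label{shift}
\big|[\Phi(\cdot/b)]\big|\le C\sqrt n\,B\,\big|[\Phi]\big|,\qquad
\big|[\Phi(b\,\cdot)]\big|\le Cb\,\big|[\Phi]\big|,
\end{equation}
where $C$ is an absolute constant. Moreover,
\begin{equation}\label{helix}
\Phi'=i(\Phi+E),\qquad\text{where}\quad |E|\le\tfrac16\quad\text{and}\quad\big|[E]\big|\le\tfrac16\big|[\Phi]\big|.
\end{equation}
\end{lemma}

\begin{proof}
All constants in this proof are absolute. Let $\mu=(4\sqrt nB)^{-1}$ and
\[
\Gamma(x)=\big(e^{ix},e^{iBx},\dots,e^{iB^{n-1}x}\big),\qquad
T(x)=\sum_{j=1}^\infty\mu^j\,\Gamma(x/b^j).
\]
Every frequency in $T$ is less than $1$, and
\begin{equation}\label{tail}
\sqrt n\sum_{j\ge1}\mu^j\le\frac1{2B}\le\frac14.
\end{equation}
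Define
\[
g_j=\big|[\Gamma(\cdot/b^j)]\big|,\qquad G=\sum_{j\ge1}\mu^jg_j,\qquad
D(x,\tilde x)=|e^{ix}-e^{i\tilde x}|+G.
\]
Clearly $|[T]|\le G$ and $|[T']|\le G$. We claim that
\begin{equation}\label{embed}
G\le2\big|[T]\big|+2|e^{ix}-e^{i\tilde x}|.
\end{equation}

Suppose first that $\tilde x-x=2\pi l$ for an integer $l\ne0$. Write $l=B^al'$ with $B\nmid l'$, and choose $j\ge1$ so that $n(j-1)\le a<nj$. Then $g_k=0$ for $1\le k<j$. The component of $\Gamma(\cdot/b^j)$ with frequency $B^{-a-1}$ shows that
\[
g_j\ge|e^{2\pi il'/B}-1|\ge4/B.
\]
By \eqref{tail}, $\sum_{k>j}\mu^kg_k\le\mu^j/B\le\frac14\mu^jg_j$. Hence $G\le\frac54\mu^jg_j$ and $|[T]|\ge\frac34\mu^jg_j$, so that $G\le2|[T]|$. In general $\tilde x-x=2\pi l+h$ with $l\in\mathbb Z$ and $|h|\le\frac\pi2|e^{ix}-e^{i\tilde x}|$. Moving $\tilde x$ by $h$ changes $G$ and $|[T]|$ by at most $|h|/4$. This proves \eqref{embed}.

Next, let $d_1=|e^{ix/b}-e^{i\tilde x/b}|$. We have $d_1\le g_1\le\sqrt n\,b\,d_1$ and $|e^{ix}-e^{i\tilde x}|\le b\,d_1$. Since $D(x/b,\tilde x/b)=d_1+\sum_{j\ge1}\mu^jg_{j+1}$, it follows that
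\begin{equation}\label{Dshift}
(2b)^{-1}D(x,\tilde x)\le D(x/b,\tilde x/b)\le\mu^{-1}D(x,\tilde x).
\end{equation}

Let $S(x)=(\frac14e^{ix},T(x))$, so that $|S|\le\frac12$, and let $Z=(\sqrt{1-|S|^2},S)$. Then $|Z|=1$ and $|Z'|\le C$. By \eqref{embed},
\[
cD\le\big|[Z]\big|\le CD,\qquad\big|[Z']\big|\le CD.
\]
For a positive integer $N$ to be chosen, define
\[
\Phi(x)=e^{ix}Z(x/N),\qquad E(x)=-iN^{-1}e^{ix}Z'(x/N).
\]
Then $\Phi'=i(\Phi+E)$. The first component of $\Phi$ is $e^{ix}$ times a number in $[\frac12,1]$, so $|e^{ix}-e^{i\tilde x}|\le2|[\Phi]|$. With $D_N=D(x/N,\tilde x/N)$, this gives
\[
|e^{ix}-e^{i\tilde x}|+D_N\le C\big|[\Phi]\big|.
\]
Consequently $|E|\le C/N$ and $|[E]|\le(C/N)|[\Phi]|$. We fix $N$ so that \eqref{helix} holds. Since $|e^{ix}-e^{i\tilde x}|\le ND_N$, the quantities $|[\Phi]|$ and $D_N$ are comparable. Thus \eqref{shift} follows from \eqref{Dshift}.
\end{proof}

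\section{Proof of Theorem \ref{main-2}}

Let $n$, $\alpha$ and $m$ be as in the first part of Theorem \ref{main-2}, and identify $\R^m$ with $(\C^{n+2})^4$. For $\xi=(\xi_1,\xi_2)\in\R^{m\times2}$, let
\[
q(\xi)=\langle i\xi_1,\xi_2\rangle.
\]
This quadratic form is a null Lagrangian. Indeed, $Dq(\xi)=(-i\xi_2,i\xi_1)$, so that
\begin{equation}\label{null}
Dq(\nabla v)=\nabla^\perp(iv)\quad\text{for every }v.
\end{equation}

Fix a smooth function $\eta$ with $0\le\eta\le1$, $\eta(t)=0$ for $t\le\frac14$, and $\eta(t)=1$ for $t\ge\frac12$. With $b=B^n$ and $\Phi$ as in Lemma \ref{profile}, define
\[
\rho(t)=\eta(bt)(1-t)_+^2,\qquad
v_k(x,t)=b^{k\alpha}\rho(t/b^k)\,\Phi(x/b^k)\quad(k\in\mathbb Z),
\]
and
\begin{equation}\label{v}
v=\Big(\sum_{k\equiv0}v_k,\ \sum_{k\equiv1}v_k,\ \sum_{k\equiv2}v_k,\ \sum_{k\equiv3}v_k\Big),
\end{equation}
where the congruences are modulo $4$. Since $v_k$ is supported in $b^{k-1}/4\le t\le b^k$, at most three terms are present at any point, and $v\in C^{1,1}_{\rm loc}(\R^2_+)$. Up to a cyclic permutation of the four blocks,
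\begin{equation}\label{scale}
v(bx,bt)=b^\alpha v(x,t).
\end{equation}
For $\frac1{2b}\le t<\frac12$ the first block of $v$ is $(1-t)^2\Phi(x)$, and $|\Phi'|\ge\frac56$. Hence \eqref{scale} implies \eqref{size}, as well as
\begin{equation}\label{dx}
|\partial_x^kv(x,t)|\le C_kt^{\alpha-k}\quad\text{for }k\ge0.
\end{equation}

\begin{lemma}\label{monotone}
If $B$ is sufficiently large, there is $\kappa>0$ such that
\begin{equation}\label{mono}
q\big(\nabla v(z)-\nabla v(\tilde z)\big)\ge\kappa\,|\nabla v(z)-\nabla v(\tilde z)|^2
\quad\text{for all }z,\tilde z\in\R^2_+.
\end{equation}
\end{lemma}

\begin{proof}
Let $z=(x,t)$, $\tilde z=(\tilde x,\tilde t)$, and $[g]=g(z)-g(\tilde z)$. By symmetry and \eqref{scale} we may assume that
\[
t\le\tilde t\quad\text{and}\quad\frac1{2b}\le t<\frac12.
\]
Set
\[
\Delta=\min\{\tilde t-t,1\}+|\Phi(x)-\Phi(\tilde x)|\le3.
\]
We will show that $q([\nabla v])\ge c\Delta^2$ and $|[\nabla v]|\le C_b\Delta$. Constants without a subscript are independent of $B$.

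Write $\partial_xv_k=ip_k$ and $\partial_tv_k=-w_k$, where
\[
p_k=b^{k(\alpha-1)}\rho(t/b^k)(\Phi+E)(x/b^k),\qquad
w_k=-b^{k(\alpha-1)}\rho'(t/b^k)\,\Phi(x/b^k).
\]
The terms with $k\le-2$ vanish at both points. Thus
\begin{equation}\label{sum}
q([\nabla v])=\sum_{k,l\ge-1,\ k\equiv l}\big\langle[p_k],[w_l]\big\rangle.
\end{equation}

We begin with the terms $k=l\in\{-1,0\}$. For these the cut-off $\eta$ equals $1$ at all heights above $\frac1{2b}$. Let
\[
a=(1-t/b^k)_+,\qquad\phi=\Phi(x/b^k),\qquad e=E(x/b^k),
\]
and define $\tilde a,\tilde\phi,\tilde e$ in the same way at $\tilde z$. Then $a\ge\tilde a\ge0$, and
\[
p_k(z)=b^{k(\alpha-1)}a^2(\phi+e),\qquad w_k(z)=2b^{k(\alpha-1)}a\phi.
\]
Put $X=a-\tilde a+\tilde a|\phi-\tilde\phi|$. Since $\phi$ and $\tilde\phi$ are unit vectors,
\[
\langle a^2\phi-\tilde a^2\tilde\phi,\,a\phi-\tilde a\tilde\phi\rangle
=(a+\tilde a)\Big\{(a-\tilde a)^2+\tfrac12a\tilde a|\phi-\tilde\phi|^2\Big\}
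\ge\tfrac13(a+\tilde a)X^2.
\]
Also $|a\phi-\tilde a\tilde\phi|\le X$, and \eqref{helix} gives $|a^2e-\tilde a^2\tilde e|\le\frac16(a+\tilde a)X$. It follows that
\[
\big\langle[p_k],[w_k]\big\rangle\ge\tfrac13\,b^{2k(\alpha-1)}(a+\tilde a)X^2.
\]
When $k=0$ we have $a\ge\frac12$. If $\tilde a\ge\frac14$, then $a-\tilde a=\tilde t-t$ and $X\ge\Delta/4$. Otherwise $X\ge\frac14\ge\Delta/12$. Therefore
\begin{equation}\label{good}
\big\langle[p_{-1}],[w_{-1}]\big\rangle+\big\langle[p_0],[w_0]\big\rangle\ge c\Delta^2.
\end{equation}

Next consider $k=l=1$. Let $r(t)=\eta(t)(1-t/b)_+^2$. Both $r$ and $r'$ are bounded and Lipschitz on $(0,\infty)$, uniformly in $b$, and
\[
p_1=b^{\alpha-1}r(t)(\Phi+E)(x/b),\qquad w_1=-b^\alpha r'(t)\,\Phi(x/b).
\]
By \eqref{helix} and the first inequality in \eqref{shift},
\begin{equation}\label{bad}
\big|\big\langle[p_1],[w_1]\big\rangle\big|\le CB^2b^{2\alpha-1}\Delta^2.
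\end{equation}

In each remaining term of \eqref{sum} we have $\max\{k,l\}\ge2$. Such a term vanishes unless $\tilde t\ge b/4\ge2$, in which case $\Delta\ge1$. Moreover $k+l\ge2$, because $k\equiv l$ modulo $4$ and $k,l\ge-1$. The number of nonzero terms is bounded, and
\[
|p_k|\le Cb^{k(\alpha-1)},\qquad|w_l|\le Cb^{1+l(\alpha-1)}.
\]
Hence their sum is at most $Cb^{2\alpha-1}\Delta^2$ in absolute value. Together with \eqref{good} and \eqref{bad}, this gives
\[
q([\nabla v])\ge\big(c-CB^{2+n(2\alpha-1)}\big)\Delta^2.
\]
The exponent of $B$ is negative, since $\alpha<\frac12-\frac1n$. So $q([\nabla v])\ge c\Delta^2$ for large $B$.

Finally, \eqref{shift} and \eqref{helix} show that $|[\nabla v_k]|\le C_b\Delta$ for $k=-1,0,1$. The terms with $k\ge2$ are bounded, and occur only if $\Delta\ge1$. Thus $|[\nabla v]|\le C_b\Delta$.
\end{proof}

The next lemma produces the integrand. The formula in its proof is a version of the convex extension formula in \cite{ALM}.

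\begin{lemma}\label{extension}
Let $\mathcal G\subset\R^{m\times2}$ be nonempty and $0<\kappa\le1$. Suppose that $q(\zeta-\zeta')\ge\kappa|\zeta-\zeta'|^2$ for all $\zeta,\zeta'\in\mathcal G$. Then there is a $C^{1,1}$ function $F$ on $\R^{m\times2}$ with $\frac\kappa2I\le D^2F\le\frac2\kappa I$, such that $F=q$ and $DF=Dq$ on $\mathcal G$.
\end{lemma}

\begin{proof}
Let $L_\zeta(\xi)=q(\xi)-q(\xi-\zeta)$, the affine function tangent to $q$ at $\zeta$. For $\zeta,\zeta'\in\mathcal G$,
\[
L_\zeta(\xi)-L_{\zeta'}(\xi)=q(\zeta-\zeta')+Dq(\zeta-\zeta')\cdot(\xi-\zeta)
\ge\frac\kappa2|\zeta-\zeta'|^2-\frac1{2\kappa}|\xi-\zeta|^2.
\]
This implies
\begin{equation}\label{sandwich}
L_{\zeta'}(\xi)+\frac\kappa4|\xi-\zeta'|^2\le L_\zeta(\xi)+\frac1\kappa|\xi-\zeta|^2.
\end{equation}
Define
\[
H(\xi)=\inf_{\zeta\in\mathcal G}\Big\{L_\zeta(\xi)+\frac1\kappa|\xi-\zeta|^2\Big\}-\frac\kappa4|\xi|^2.
\]
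By \eqref{sandwich}, $H$ lies above each of the affine functions $L_{\zeta'}(\xi)+\frac\kappa4(|\xi-\zeta'|^2-|\xi|^2)$. So does its convex envelope $\overline H$. The function $F=\overline H+\frac\kappa4|\xi|^2$ therefore satisfies
\[
L_\zeta(\xi)\le F(\xi)\le L_\zeta(\xi)+\kappa^{-1}|\xi-\zeta|^2\quad\text{for }\zeta\in\mathcal G.
\]
Thus $F=q$ and $DF=Dq$ on $\mathcal G$.

Since $H$ is an infimum of quadratic polynomials with the same Hessian,
\[
\overline H(\xi+h)+\overline H(\xi-h)\le H(\xi+h)+H(\xi-h)
\le2H(\xi)+\Big(\frac2\kappa-\frac\kappa2\Big)|h|^2.
\]
The left side is convex in $\xi$, so $H$ may be replaced by $\overline H$ on the right. Hence the convex function $\overline H$ is $C^{1,1}$, and the bounds on $D^2F$ follow.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main-2}]
Fix $B$ as in Lemma \ref{monotone}, and apply Lemma \ref{extension} to the closure $\mathcal G$ of $\nabla v(\R^2_+)$. By \eqref{size}, $0\in\mathcal G$. In view of \eqref{null},
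\begin{equation}\label{flux}
F(0)=0,\qquad DF(0)=0,\qquad DF(\nabla v)=\nabla^\perp(iv).
\end{equation}
In particular, $v$ solves \eqref{auto}. This proves the first part.

Now let $F$ satisfy \eqref{convex}, and let $v$ be any solution with $|v|\le Ct^\alpha$, where $\frac12\le\alpha<1$. Write $B_R^+=B(0,R)\cap\R^2_+$. Caccioppoli's inequality, with a cut-off that vanishes for $t<\tau$, gives
\[
\int_{B_R^+\cap\{t>2\tau\}}|\nabla v|^2\le C\big(R^{2\alpha}+R\tau^{2\alpha-1}\big)\le CR^{2\alpha}
\quad\text{for }0<\tau<R.
\]
Hence $v\in H^1(B_R^+)$, with zero trace on $\{t=0\}$. Let $w(x,t)=v(x+h,t)-v(x,t)$. For $R>|h|$, the boundary Caccioppoli inequality for the difference of two solutions yields
\[
\int_{B_R^+}|\nabla w|^2\le\frac C{R^2}\int_{B_{2R}^+}|w|^2\le Ch^2R^{2\alpha-2}.
\]
Letting $R\to\infty$ we find that $w=0$, so $v=v(t)$. The equation now says that $D_{\xi_2}F(0,v')$ is constant. By \eqref{convex}, $v'$ is constant, and the bound on $v$ forces $v=0$.
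\end{proof}

\section{Lower bounds near the boundary}

From now on $v$ and $F$ are the functions constructed in Section 4. For $a,h>0$, let $\nu=a^{1/(1-\alpha)}$ and
\begin{equation}\label{V}
V(x,t)=V_{a,h}(x,t)=\nu\,v\big(x/\nu,(t+h)/\nu\big),\qquad t\ge0.
\end{equation}
By \eqref{size}, \eqref{dx} and \eqref{flux}, with constants independent of $a$ and $h$,
\begin{equation}\label{Vest}
\begin{gathered}
|V|\approx a(t+h)^\alpha,\qquad|\nabla V|\approx a(t+h)^{\alpha-1},\qquad
|\partial_x^kV|\le C_ka(t+h)^{\alpha-k},\\
DF(\nabla V)=\nabla^\perp(iV).
\end{gathered}
\end{equation}
We show in this section that a solution which shares the boundary data of such a function on part of the boundary must be large, whatever its data elsewhere.

Let $\psi:\R\to\R$ satisfy $|\psi'|\le1$. For $x\in\R^d$ put $t=x_2-\psi(x_1)$, and let
\[
D_r=\big\{|x_k|<r\text{ for }k\ne2,\ 0<t<r\big\},\qquad
I_r=\big\{|x_k|<r\text{ for }k\ne2,\ t=0\big\}.
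\]

\begin{lemma}\label{amplify}
Let $0<\alpha<\frac12$, and let $\mathbf A(x,\xi)$ be the gradient in $\xi$ of an integrand satisfying \eqref{convex}. Let $u,\tilde u\in H^1(D_{2r})$ and $f\in L^2(D_{2r})$. Suppose that
\begin{equation}\label{weak}
\int_{D_{2r}}\big\{\mathbf A(x,\nabla\tilde u)-\mathbf A(x,\nabla u)-f\big\}\cdot\nabla\varphi=0
\end{equation}
in one of the following senses:
\begin{enumerate}
\item[(D)] $u=\tilde u$ on $I_{2r}$, and \eqref{weak} holds for $\varphi\in H_0^1(D_{2r})$;
\item[(N)] \eqref{weak} holds for $\varphi\in H^1(D_{2r})$ vanishing near $\partial D_{2r}\setminus I_{2r}$.
\end{enumerate}
Suppose also that, for some numbers $a>0$, $e\ge0$ and $K\ge1$,
\begin{equation}\label{grow}
K^{-1}at^\alpha-e\le|\tilde u|\le Kat^\alpha+e\quad\text{in }D_{2r}.
\end{equation}
Then
\begin{equation}\label{amp}
ar^\alpha\le C\Big\{\av{u}{D_{2r}}+r\av{f}{D_{2r}}+e\Big\},
\end{equation}
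where $C$ depends only on $d,\alpha,\kappa_1,\kappa_2$ and $K$.
\end{lemma}

\begin{proof}
Let $X$ denote the expression in braces in \eqref{amp}, and let $w=\tilde u-u$. In either case we may test \eqref{weak} with $\zeta^2w$, where $\zeta=1$ on $D_r$, $\zeta=0$ outside $D_{3r/2}$, and $|\nabla\zeta|\le C/r$. This gives
\[
r\av{\nabla w}{D_r}\le C\Big\{\av{w}{D_{2r}}+r\av{f}{D_{2r}}\Big\}\le C(X+ar^\alpha).
\]
For $0<\sigma<1$ let $S_\sigma=D_r\cap\{t<\sigma r\}$. Integration of $\partial_2w$ along vertical segments shows that
\[
\av{w}{S_\sigma}\le\av{w}{S_{\sigma^2}}+\sigma^{1/2}r\av{\nabla w}{D_r}.
\]
Combining these inequalities with \eqref{grow}, we obtain
\[
c\,\sigma^\alpha ar^\alpha\le C\big(\sigma^{2\alpha}+\sigma^{1/2}\big)ar^\alpha+C_\sigma X.
\]
Since $0<\alpha<\frac12$, the first term on the right can be absorbed if $\sigma$ is small.
\end{proof}

For the proof of Theorem \ref{main-3} we recall two classical facts (see \cite{Meyers,Giaquinta}). The first is Meyers' estimate. If $Q$ is a square, $\mathbf B$ is bounded, measurable and uniformly positive definite, and $w\in H_0^1(Q)$ solves $\dv(\mathbf B\nabla w)=\dv f$ with $f\in L^p(Q)$ for some $p>2$, then $\nabla w\in L^{p_1}(Q)$ for some $p_1>2$. In particular, $w\in C(\overline Q)$. The second is Morrey's theorem. In two dimensions, $H^1_{\rm loc}$ solutions of \eqref{auto} are smooth if the integrand is smooth and satisfies \eqref{convex}.

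\begin{proof}[\bf Proof of Theorem \ref{main-3}]
Take $n=3$ and $\alpha=\frac18$, so that $m=40$. Let $\widetilde F$ be a mollification of $F$. It is smooth, it satisfies \eqref{convex}, and $|D\widetilde F-DF|\le C$. We prove the theorem for $\widetilde F$.

(i) Place the origin at a point of $\overline\Omega$ where $x_2$ is minimal. Near this point $\Omega=\{x_2>\psi(x_1)\}$, and $\omega(r)=\sup_{|x_1|\le2r}|\psi'|$ tends to $0$ with $r$. Let $0<\tau<1$, $h=\tau r$, and
\[
\tilde u(x)=V_{1,h}\big(x_1,x_2-\psi(x_1)\big),\qquad
f=D\widetilde F(\nabla\tilde u)-\nabla^\perp(i\tilde u).
\]
By \eqref{Vest}, $|f|\le C\{1+\omega(r)h^{\alpha-1}\}$ in $D_{2r}$. Let $u$ be the minimizer with boundary values $\zeta\tilde u$, where $0\le\zeta\le1$ is a cut-off supported near the origin and equal to $1$ on $I_{2r}$. Then $\|u\|_{L^\infty(\partial\Omega)}\le Ch^\alpha$. Case (D) of Lemma \ref{amplify}, with $a=1$ and $e=Ch^\alpha$, gives
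\[
r^\alpha\le C\|u\|_{L^\infty(\Omega)}+Cr^\alpha\big\{r^{1-\alpha}+\omega(r)\tau^{\alpha-1}+\tau^\alpha\big\}.
\]
We choose first $\tau$ and then $r$ small, and obtain $\|u\|_{L^\infty(\Omega)}\ge cr^\alpha=c\,\tau^{-\alpha}h^\alpha$. As $\tau$ may be arbitrarily small, (i) follows.

(ii) Let $Q=(-1,1)\times(0,2)$. The field $\xi\mapsto D\widetilde F(\nabla v+\xi)-DF(\nabla v)$ is strongly monotone, Lipschitz, and bounded by $C(1+|\xi|)$. Hence there is $w\in H_0^1(Q)$ with
\[
\dv\big\{D\widetilde F(\nabla v+\nabla w)-DF(\nabla v)\big\}=0.
\]
This has the form $\dv(\mathbf B\nabla w)=\dv f$ with $f$ bounded, so $w\in C(\overline Q)$. Thus $u_1=v+w$ is a solution for $\widetilde F$, is continuous on $\overline Q$, and equals $v$ on $\partial Q$. By \eqref{size}, $u_1\notin H^1(Q)$.

Next, the function $g=\min\{1,t/(1-|x|)\}\,v$ is continuous on $\overline Q$ and equals $v$ on $\partial Q$. By \eqref{size}, $|\nabla g|\le C(t+1-|x|)^{\alpha-1}$. Hence $g\in W^{1,p}(Q)$ for some $p>2$. Let $u_2\in H^1(Q)$ be the minimizer with boundary values $g$. Meyers' estimate for $u_2-g$ shows that $u_2\in C(\overline Q)$. Both $u_1$ and $u_2$ are smooth in $Q$ by Morrey's theorem, and only one of them has finite energy.
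\end{proof}

\section{Proof of Theorem \ref{main-1}}

We first fix the exponents. Choose $\theta\in(0,1/s)$ with $1-\theta/2<\gamma$, and then $\lambda$ with
\[
\theta<\lambda<\min\{1/s,\,(2+\theta)/3\}.
\]
Take $\alpha<\frac12$ so close to $\frac12$ that
\begin{equation}\label{exp}
1-\alpha\theta<\gamma,\qquad(2-2\alpha)\theta<\lambda,\qquad3\lambda<2+2\alpha\theta.
\end{equation}
Let $m$, $v$ and $F$ be given by Section 4 for this $\alpha$. Three small scales will occur:
\[
\ep\ \ll\ \ell=\ep^\lambda\ \ll\ h=\ep^\theta.
\]
They are the period of the laminate, the period of the corrugation, and the length of the shortest wave.

The corrector of a laminate takes its values on a curve. The following lemma shows that local averages of these values can nevertheless be prescribed freely.

\begin{lemma}\label{corrugate}
Let $\eta_0>0$ and $\chi(y)=\eta_0(\sin2\pi ky)_{k=1}^m$ for $y\in\R$. There exist $g_0>0$ and a smooth real function $\Theta(z_1,g)$, defined for $z_1\in\R$ and $g\in\R^m$ with $|g|\le g_0$ and $1$-periodic in $z_1$, such that
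\[
\int_0^1\chi\big(\Theta(z_1,g)\big)\,dz_1=g.
\]
\end{lemma}

\begin{proof}
Let $\Theta_0(z_1)=\sin2\pi z_1$, and consider the map
\[
\R^m\ni p\longmapsto\int_0^1\chi\big(\Theta_0+\langle p,\chi'(\Theta_0)\rangle\big)\,dz_1.
\]
It vanishes at $p=0$, since $\chi$ is odd. Its derivative there is $\int_0^1\chi'(\Theta_0)\otimes\chi'(\Theta_0)\,dz_1$. This matrix is positive definite, because the components of $\chi'$ are linearly independent on $[-1,1]$. The inverse function theorem completes the proof.
\end{proof}

In order that only these averages matter, we make the system linear at the gradients produced by the corrugation.

\begin{lemma}\label{glue}
There is $\Lambda>1$, depending only on $F$, with the following property. Let $\ep_0=1$ and $h_j=\ep_j^\theta$, and suppose that $0<\Lambda^2\ep_j/h_j<\ep_{j-1}$ for $j\ge1$. Then there is a $C^{1,1}$ function $F^\sharp$ on $\R^{m\times2}$ satisfying \eqref{convex}, with $DF^\sharp(0)=0$ and $F^\sharp(\xi)=\frac12|\xi|^2$ for $|\xi|\ge1$, such that for $j\ge1$,
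\begin{align}
DF^\sharp(\xi)&=DF(\xi)&&\text{if }\ep_j\le|\xi|\le\ep_j/h_j,\label{g1}\\
|DF^\sharp(\xi)-\xi|&\le C\ep_j/h_j&&\text{if }|\xi|\le\ep_{j-1}/\Lambda.\label{g2}
\end{align}
The constant $C$ and the constants in \eqref{convex} depend only on $F$.
\end{lemma}

\begin{proof}
The intervals $J_j=[\ep_j/\Lambda,\Lambda\ep_j/h_j]$ are disjoint and lie in $(0,1)$. For large $\Lambda$, choose a smooth $\omega:\R\to[0,1]$ with $|\omega'|+|\omega''|\le C/\log\Lambda$, such that $\omega(\log r)=1$ on each $[\ep_j,\ep_j/h_j]$ and $\omega(\log r)=0$ outside $\bigcup J_j$. Set
\[
F^\sharp(\xi)=\omega(\log|\xi|)F(\xi)+\tfrac12\big(1-\omega(\log|\xi|)\big)|\xi|^2.
\]
By \eqref{flux}, $|F(\xi)|\le C|\xi|^2$ and $|DF(\xi)|\le C|\xi|$. Hence $F^\sharp$ is $C^1$ at the origin, and elsewhere
\[
D^2F^\sharp=\omega D^2F+(1-\omega)I+O(1/\log\Lambda).
\]
This gives \eqref{convex} if $\Lambda$ is large, and \eqref{g1} is clear. The left side of \eqref{g2} is always at most $C|\xi|$, and it vanishes for $\Lambda\ep_j/h_j\le|\xi|\le\ep_{j-1}/\Lambda$.
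\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main-1}]
The numbers $\ep_j$ are chosen inductively. No constant below depends on this sequence, and each smallness condition on $\ep_j$ depends only on $j$ and $\ep_{j-1}$.

\medskip
\noindent{\it Step 1. The integrand.}
For $\xi\in\R^{m\times d}$ let
\[
G(\xi)=F^\sharp(\xi_1,\xi_2)-\tfrac12|\xi_1|^2-\tfrac12|\xi_2|^2.
\]
Fix a matrix $M$ whose first column has length $4$. Fix a smooth $\vartheta$ on $\R^{m\times d}$ with $\vartheta(\xi)=1$ for $|\xi|\le1$ and $\vartheta(\xi)=0$ for $|\xi|\ge2$. With $\chi$ as in Lemma \ref{corrugate}, let
\[
H(y)=\nabla_y\big(\chi(y_2)\big),\qquad H^*(y)=\nabla_y^\perp\big(i\chi(y_2)\big),
\]
and define
\[
W(y,\xi)=\tfrac12|\xi|^2+G\big(\xi-M-H(y)\big)+\vartheta(\xi-M)\big(H^*(y)-H(y)\big)\cdot(\xi-M).
\]
By Lemma \ref{glue}, the sum of the first two terms satisfies \eqref{convex}. The Hessian of the third is $O(\eta_0)$. We fix $\eta_0$ so small that $W$ satisfies \eqref{convex} and $|H|\le\frac12$. Since $W(y,\xi)=\frac12|\xi|^2$ for $|\xi|\le1$, condition \eqref{per} holds. Also, $A=D_\xi W$ is Lipschitz in $y$ and depends only on $y_2$ and $\xi$.

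We regard an $m\times2$ matrix as an $m\times d$ matrix by adding zero columns. For $\xi\in\R^{m\times2}$ with $|\xi|<\frac12$,
\begin{equation}\label{A}
A\big(y,M+H(y)+\xi\big)=M+H^*(y)+DF^\sharp(\xi).
\end{equation}
The field $H^*$ is divergence free and has mean zero. Taking $\xi=0$, we see that $\chi(y_2)$ is the corrector for $M$, and that $\widehat A(M)=M$. Let $u_0=Mx$, so that $\mathcal L_0(u_0)=0$.

\medskip
\noindent{\it Step 2. The domain.}
Write $\ep=\ep_j$, $h=\ep^\theta$ and $\ell=\ep^\lambda$. Let $V=V_{a,h}$ be given by \eqref{V}, with
\[
a=c_1\ep h^{-\alpha}=c_1\ep^{1-\alpha\theta},\qquad\text{and set}\quad g(x_1)=-V(x_1,0)/\ep.
\]
By \eqref{Vest} we may fix $c_1>0$ so small that $|g|\le g_0$ and $|\nabla V|\le\ep/h$. Since $a/\ep\to\infty$ as $\ep\to0$, for small $\ep$ we have
\begin{equation}\label{range}
\ep\le|\nabla V|\le\ep/h\quad\text{for }0\le t\le1.
\end{equation}
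Moreover $|g^{(k)}|\le C_kh^{-k}$. Hence the function
\[
\psi_j(x_1)=\ep\,\Theta\big(x_1/\ell,g(x_1)\big)
\]
satisfies $|\psi_j^{(k)}|\le C_k\ep\ell^{-k}$ for $k\ge0$. In particular $\|\psi_j\|_{C^s}\le C\ep^{1-\lambda s}$, and $\lambda s<1$.

Let $x'=(x_1,x_3,\dots,x_d)$ and $r_j=2^{-j-4}$. Choose smooth functions $\zeta_j(x')$ with disjoint supports, such that $\zeta_j=1$ on the cube with center $(2^{-j},0,\dots,0)$ and side $4r_j$, and $\zeta_j=0$ outside the concentric cube of side $6r_j$. We take $\ep_j$ so small that $|\psi_j'|\le1$ and $\|\zeta_j\psi_j\|_{C^s}\le2^{-j-1}$. Start with a bounded smooth domain that coincides with $\{x_2>0\}$ in $(-2,2)^d$. Define $\Omega$ by replacing this part with
\[
\Big\{x\in(-2,2)^d:\ x_2>\sum_{j\ge1}\zeta_j(x')\psi_j(x_1)\Big\}.
\]
Then $\Omega$ is a bounded $C^s$ domain.

Fix $j$, and let $r=r_j$ and $t=x_2-\psi_j(x_1)$. Let $D_{2r}\subset\Omega$ and $I_{2r}\subset\partial\Omega$ be the sets of Section 5, now centered at $x_1=2^{-j}$.

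\medskip
\noindent{\it Step 3. An approximate solution.}
By Lemma \ref{corrugate}, the periodic function $z_1\mapsto\chi(\Theta(z_1,g))-g$ has mean zero. Let $R(z_1,z_2,g)$ be its bounded harmonic extension to $z_2>0$. Let $\widetilde R$ be the decaying conjugate function, so that
\[
\nabla_z^\perp\widetilde R=\nabla_zR,\qquad\nabla_z^\perp R=-\nabla_z\widetilde R.
\]
By Fourier series, $R$, $\widetilde R$ and their first derivatives in $(z,g)$ are bounded by $Ce^{-z_2}$. Evaluate them at $(x_1/\ell,t/\ell,g(x_1))$, and define functions of $(x_1,t)$ by
\[
(P,P^*)=
\begin{cases}
(-\ep R,\,-\ep\widetilde R)&\text{for the Dirichlet problem},\\
(i\ep\widetilde R,\,-i\ep R)&\text{for the Neumann problem}.
\end{cases}
\]
In both cases $|P|\le C\ep$ and, with gradients taken in $(x_1,t)$,
\begin{equation}\label{P}
|\nabla P|+|\nabla P^*|\le C\frac\ep\ell e^{-t/\ell},\qquad
|\nabla P-\nabla^\perp P^*|\le C\frac\ep he^{-t/\ell}.
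\end{equation}

We take $\ep=\ep_j$ so small that $|\nabla V|+|\nabla P|\le C\ep/\ell\le\ep_{j-1}/\Lambda$. For $0<t<1$ we estimate
\[
DF^\sharp(\nabla V+\nabla P)-DF(\nabla V)-\nabla P
\]
in two ways. By \eqref{g1} and \eqref{range}, it is bounded by $C|\nabla P|$. By \eqref{g2} and \eqref{range}, it is also bounded by $C\ep/h$. In view of \eqref{Vest} and \eqref{P}, it follows that
\begin{equation}\label{flat}
\big|DF^\sharp(\nabla V+\nabla P)-\nabla^\perp(iV+P^*)\big|
\le C\min\Big\{\frac\ep h,\ \frac\ep\ell e^{-t/\ell}\Big\}.
\end{equation}

We now return to the variables $x$. In $D_{2r}$ let
\[
U(x)=(V+P)\big(x_1,x_2-\psi_j(x_1)\big),\qquad
U^*(x)=(iV+P^*)\big(x_1,x_2-\psi_j(x_1)\big),
\]
and $f=DF^\sharp(\nabla U)-\nabla^\perp U^*$. Since $|\psi_j'|\le C\ep/\ell$, the chain rule and \eqref{flat} give
\[
|f|\le C\min\Big\{\frac\ep h,\ \frac\ep\ell e^{-t/\ell}\Big\}
+C\frac\ep\ell\Big\{a(t+h)^{\alpha-1}+\frac\ep\ell e^{-t/\ell}\Big\}.
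\]
Note that $\int_0^\infty a^2(t+h)^{2\alpha-2}\,dt\le C\ep^2/h\le C\ep^2/\ell$. Hence, on every vertical segment,
\[
\int_0^{2r}|f|^2\,dt\le C\Big\{\frac{\ep^2\ell}{h^2}\log\frac1\ep+\frac{\ep^4}{\ell^3}\Big\}
\le Ca^2\Big\{\ep^{\lambda-(2-2\alpha)\theta}\log\frac1\ep+\ep^{2+2\alpha\theta-3\lambda}\Big\}.
\]
By \eqref{exp}, there is $\beta>0$ such that
\begin{equation}\label{f}
r\av{f}{D_{2r}}\le Ca\ep^\beta.
\end{equation}

\medskip
\noindent{\it Step 4. Conclusion.}
Let
\[
\tilde u=\ep\chi(x_2/\ep)+U,\qquad\tilde u^*=i\ep\chi(x_2/\ep)+U^*,\qquad u=u_\ep-u_0,
\]
and $\mathbf A(x,\xi)=A(x/\ep,M+\xi)-M$. For small $\ep$ we have $|\nabla U|<\frac12$, so \eqref{A} gives
\begin{equation}\label{approx}
\mathbf A(x,\nabla\tilde u)=\nabla^\perp\tilde u^*+f\quad\text{in }D_{2r}.
\end{equation}
On $I_{2r}$ we have $x_2/\ep=\Theta(x_1/\ell,g(x_1))$, and therefore
\[
\ep\chi(x_2/\ep)+V=\ep(g+R)-\ep g=\ep R.
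\]

For the Dirichlet problem this shows that $\tilde u=0=u$ on $I_{2r}$. Both $\nabla^\perp\tilde u^*$ and $\mathbf A(x,\nabla u)$ are divergence free. By \eqref{approx}, we are in case (D) of Lemma \ref{amplify}.

For the Neumann problem it shows that $\tilde u^*=0$ on $I_{2r}$. Thus $\int\nabla^\perp\tilde u^*\cdot\nabla\varphi=0$ for the test functions in case (N). Since $\widehat A(M)=M$, \eqref{NP} gives $\int\mathbf A(x,\nabla u)\cdot\nabla\varphi=0$ as well. So we are in case (N).

In both cases $|\tilde u-V|\le C\ep$ and $ah^\alpha=c_1\ep$. By \eqref{Vest}, condition \eqref{grow} holds with $e=C\ep$. It now follows from \eqref{amp} and \eqref{f} that
\[
ar_j^\alpha\le Cr_j^{-d/2}\|u_\ep-u_0\|_{L^2(\Omega)}+Ca\big(\ep^\beta+\ep^{\alpha\theta}\big).
\]
Recall that $1-\alpha\theta<\gamma$. If $\ep=\ep_j$ is small enough in terms of $r_j$, we conclude that
\[
\|u_{\ep_j}-u_0\|_{L^2(\Omega)}\ge c\,r_j^{\alpha+d/2}\,\ep_j^{1-\alpha\theta}\ge\ep_j^\gamma.\qedhere
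\]
\end{proof}

\begin{remark}
The proof uses only \eqref{exp} and $0<\theta<\lambda<1/s$. Take $n=3$, $\alpha=\frac18$, $\lambda<\min\{1/s,2/3\}$ and $\theta=\lambda/2$. We find that, already with $m=40$, for every finite $s$ the bound \eqref{lower} holds in some $C^s$ domain with some $\gamma<1$.
\end{remark}

\begin{remark}\label{elastic}
The Dirichlet example can be realized by an energy that depends only on the linearized strain, in dimension $d=m+2$. Let $W$ be the integrand of Step 1 on $\R^{m\times2}$. For $\xi\in\R^{d\times d}$, let $\mathcal B(\xi)$ be the lower left $m\times2$ block of $\xi+\xi^T$. Define $W_{\rm el}(y,\xi)$ as $W(y,\mathcal B(\xi))$ plus the squared norms of the two diagonal blocks of $\xi+\xi^T$. This is a uniformly convex function of $\xi+\xi^T$.

For a displacement $(0,0,w(x_1,x_2))$, the stress has off-diagonal blocks $A(y,\nabla w)$ and $A(y,\nabla w)^T$, and its diagonal blocks vanish. The transposed block does not contribute to the divergence, since it is independent of $x_3,\dots,x_d$. Hence Steps 2--4 give an approximate solution with the same error. Case (D) of Lemma \ref{amplify} uses the equation only through Caccioppoli's inequality, which remains valid by the first Korn inequality. Thus \eqref{lower} holds for $W_{\rm el}$, and \eqref{linear} does not extend to elasticity with a nonlinear stress--strain law in high dimensions.
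\end{remark}

\begin{thebibliography}{99}

\bibitem{AL} M. Avellaneda and F. Lin, {\it Compactness methods in the theory of homogenization}, Comm. Pure Appl. Math. {\bf 40} (1987).

\bibitem{ALM} D. Azagra, E. Le Gruyer, and C. Mudarra, {\it Explicit formulas for $C^{1,1}$ and $C^{1,\omega}_{\rm conv}$ extensions of $1$-jets in Hilbert and superreflexive spaces}, J. Funct. Anal. {\bf 274} (2018).

\bibitem{FZ} W. M. Feldman and Y. P. Zhang, {\it Continuity properties for divergence form boundary data homogenization problems}, Anal. PDE {\bf 12} (2019).

\bibitem{FN} J. Fischer and S. Neukamm, {\it Optimal homogenization rates in stochastic homogenization of nonlinear uniformly elliptic equations and systems}, Arch. Ration. Mech. Anal. {\bf 242} (2021).

\bibitem{Giaquinta} M. Giaquinta, {\it Multiple Integrals in the Calculus of Variations and Nonlinear Elliptic Systems}, Princeton University Press, 1983.

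\bibitem{KLS} C. Kenig, F. Lin, and Z. Shen, {\it Convergence rates in $L^2$ for elliptic homogenization problems}, Arch. Ration. Mech. Anal. {\bf 203} (2012).

\bibitem{Meyers} N. G. Meyers, {\it An $L^p$-estimate for the gradient of solutions of second order elliptic divergence equations}, Ann. Scuola Norm. Sup. Pisa {\bf 17} (1963).

\bibitem{Pastukhova} S. E. Pastukhova, {\it Operator estimates in nonlinear problems of reiterated homogenization}, Proc. Steklov Inst. Math. {\bf 261} (2008).

\bibitem{Shen} Z. Shen, {\it Boundary estimates in elliptic homogenization}, Anal. PDE {\bf 10} (2017); arXiv:1505.00694.

\bibitem{Smale} S. Smale, {\it Differentiable dynamical systems}, Bull. Amer. Math. Soc. {\bf 73} (1967).

\bibitem{Suslina} T. A. Suslina, {\it Homogenization of the Dirichlet problem for elliptic systems: $L_2$-operator error estimates}, Mathematika {\bf 59} (2013).

\bibitem{SY} V. \v Sver\'ak and X. Yan, {\it A singular minimizer of a smooth strongly convex functional in three dimensions}, Calc. Var. Partial Differential Equations {\bf 10} (2000).

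\bibitem{WXZ1} L. Wang, Q. Xu, and P. Zhao, {\it Quantitative estimates on periodic homogenization of nonlinear elliptic operators}, arXiv:1807.10865.

\bibitem{WXZ2} L. Wang, Q. Xu, and P. Zhao, {\it Quantitative estimates for homogenization of nonlinear elliptic operators in perforated domains}, arXiv:2001.06317.

\bibitem{Wolff} T. H. Wolff, {\it Gap series constructions for the $p$-Laplacian}, J. Anal. Math. {\bf 102} (2007).

\end{thebibliography}

\end{document}
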